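# A Torelli theorem for asymptotically conical G₂–manifolds: G₂ analogues of the Gibbons–Hawking spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine entire moduli spaces of asymptotically conical (AC) G₂–manifolds, of arbitrarily large dimension. For an infinite family of quotients of the G₂–cone over $S^3\times S^3$ we describe a resolution on which the period map is a bijection from the moduli space of AC G₂–metrics onto an explicit simplicial cone. For an infinite subfamily we classify all AC G₂–manifolds with the given cone, with no assumption on topology or symmetry. The same resolutions also carry complete G₂–metrics with volume growth $r^5$. The metrics are invariant under a group acting with cohomogeneity two. The proofs are not perturbative: they rest on a comparison principle for a degenerate elliptic system on a half-plane.

## 1. Introduction

Kronheimer [Kr] proved that an ALE hyperkähler 4-manifold is determined by its periods, and he identified the periods that occur. For cyclic groups the resulting metrics are those of Gibbons–Hawking [GH]. Conlon–Hein [CH] classified AC Calabi–Yau manifolds. Both theories depend on complex geometry, which is not available for G₂–manifolds.

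In the G₂ setting, Karigiannis–Lotay [KL] developed the local deformation theory of AC metrics and proved the uniqueness of the three Bryant–Salamon examples [BS]. Foscolo–Haskins–Nordström [FHN1] found infinitely many further AC metrics, again with a uniqueness statement, and in [FHN3] they extended the deformation and rigidity theory to asymptotically locally conical spaces. These uniqueness results reduce to ODEs, and the AC metrics they concern are rigid up to scale. Analytic constructions such as [J, FHN2] produce larger families, but only close to a degenerate limit. The problem of following such families through large deformations is raised in the introduction of [FHN1].

### Main results

In this paper we solve the global existence and uniqueness problem for a family of cones whose moduli spaces have unbounded dimension.

Let $\mathrm C$ be the G₂–cone over the homogeneous nearly Kähler manifold $S^3\times S^3=\mathrm{SU}(2)\times\mathrm{SU}(2)$. Given $k,l\ge0$, choose diagonal matrices $\zeta,\omega\in\mathrm{SU}(2)$ of orders $2k+1$ and $2l+1$. The automorphisms
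$$(g,g')\mapsto(\zeta g\zeta,\ g'\zeta),\qquad (g,g')\mapsto(\omega^{-1}g\omega,\ g'\omega)$$
generate a freely acting group $\Gamma_{k,l}\cong\mathbb Z_{2k+1}\times\mathbb Z_{2l+1}$. The quotient cone has an action of a group $\mathcal G$ locally isomorphic to $\mathrm{SU}(2)\times T^2$, in which $\mathrm{SU}(2)$ multiplies $g'$ on the left.

A complete connected G₂–manifold $(M,\varphi)$ is *AC, asymptotic to $\mathrm C/\Gamma$ with rate $\nu<0$*, if the complement of a compact set is identified with the end of the cone so that $|\nabla^j(\varphi-\varphi_{\mathrm C})|=O(r^{\nu-j})$ for all $j$.

In Section 4 we define a simply connected $\mathcal G$–manifold $X_{k,l}$ with $b_2=k+l$ and $b_3=k+l+1$. The simplest one is $X_{0,0}=S^3\times\mathbb R^4$. A basis of $H_3(X_{k,l};\mathbb R)$ is given by a 3-sphere $L_0$ and copies $L_1,\dots,L_k,L_1',\dots,L_l'$ of $S^1\times S^2$. Let $V_j,V_j'$ denote the periods of $\varphi$ on these cycles, and set
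$$\Pi_{k,l}=\{V_0>0,\quad 0<V_1<\dots<V_k,\quad 0<V_1'<\dots<V_l'\}.$$

**Theorem A.** *For every $V\in\Pi_{k,l}$ there is a $\mathcal G$–invariant torsion-free G₂–structure $\varphi_V$ on $X_{k,l}$ with periods $V$. Its metric is complete, has holonomy G₂, and is asymptotic to $\mathrm C/\Gamma_{k,l}$ with rate $-3$.*

**Theorem B.** *Let $(M,\varphi)$ be an AC G₂–manifold asymptotic to $\mathrm C/\Gamma_{k,l}$ with any negative rate. Suppose that $\varphi$ integrates to zero over the $\mathrm{SU}(2)$–orbits in the end. Then $\mathcal G$ acts on $(M,\varphi)$, and $(M,\varphi)$ is equivariantly isomorphic to $(X_{k,l},\varphi_V)$ for exactly one $V\in\Pi_{k,l}$.*

The $\mathrm{SU}(2)$–orbits are null-homologous in $X_{k,l}$, so the hypothesis is automatic on this manifold. The period map therefore identifies its AC moduli space with $\Pi_{k,l}$. When $l=0$ we can drop the hypothesis.

**Theorem C.** *Every AC G₂–manifold asymptotic to $\mathrm C/\Gamma_{k,0}$ is either one of the spaces $(X_{k,0},\varphi_V)$ or a free quotient of a Bryant–Salamon metric on $S^3\times\mathbb R^4$.*

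For $k,l\ge1$ we do not classify the AC manifolds on which the integral in Theorem B is nonzero.

The existence argument also produces a second asymptotic geometry. Let $\xi_1,\xi_2$ be the generators of the torus fixed in Section 2.

**Theorem D.** *For every $V\in\Pi_{k,l}$ and all $\mu_1,\mu_2>0$ there is a complete $\mathcal G$–invariant metric on $X_{k,l}$ with holonomy G₂, periods $V$, and $\sup|\xi_2|=1/\mu_1$, $\sup|\xi_1|=1/\mu_2$. Its balls of large radius $R$ have volume comparable to $R^5$.*

### Analogies with the Gibbons–Hawking ansatz

A Gibbons–Hawking metric is specified by finitely many centres and an additive constant in the harmonic function. Our metrics are specified by $k+l+2$ points on the boundary of a half-plane and by the constants $\mu_1,\mu_2$. Theorem A gives analogues of the multi-Eguchi–Hanson spaces, and Theorem D gives analogues of the multi-Taub–NUT spaces with two bounded circles.

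The linear Laplace equation is replaced by the system
$$A_{xx}+B\Big(\frac{AA_y}{y}\Big)_y=0,\qquad B_{xx}+A\Big(\frac{BB_y}{y}\Big)_y=0 .$$
What makes it tractable is that it preserves convexity in $x$. Convex solutions obey a comparison principle for the order in which $A$ increases and $B$ decreases.

Our reduction builds on the $T^2$–reductions of Apostolov–Salamon [AS] and Madsen–Swann [MS]. The closest earlier work is by Aslan–Trinca [AT], who characterised $T^2\times\mathrm{SU}(2)$–invariant G₂–manifolds locally and studied their multi-moment maps. The proof of convexity adapts Korevaar's concavity maximum principle [Ko].

### Plan of the paper

Section 2 derives the system and records explicit solutions. Section 3 solves it with piecewise linear boundary values. Section 4 shows that the resulting G₂–structures close up smoothly. Section 5 proves Theorems A and D, and Section 6 proves Theorems B and C.

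## 2. Invariant G₂–structures and the fundamental system

Throughout,
$$\mathcal G=(\mathrm{SU}(2)\times\mathbb R^2)\big/\{((-1)^{i+j},2\pi i,2\pi j):i,j\in\mathbb Z\}.$$
Let $\theta_1,\theta_2$ be coordinates on $\mathbb R^2$ and $\xi_i=\partial/\partial\theta_i$. Let $\sigma_i$ be left-invariant forms on $\mathrm{SU}(2)$ with $d\sigma_1=\sigma_{23}:=\sigma_2\wedge\sigma_3$ and cyclically. The dual basis $X_i$ satisfies $\exp(2\pi X_i)=-1$. We use the same letters for the vector fields generated by an action. Put $\mathbb H=\{(x,y):y>0\}$ and $s=y^2$.

### 2.1. Moment maps

Let $\mathcal G$ act on a G₂–manifold $(M,\varphi)$ with $b_1(M)=0$, and let $\psi=*\varphi$. Define an invariant function $x$ and equivariant maps $\mathbf a,\mathbf b,\mathbf y:M\to\mathbb R^3$ by
$$dx=-\varphi(\xi_1,\xi_2,\cdot),\quad \mathbf a_i=\varphi(\xi_1,X_j,X_k),\quad \mathbf b_i=\varphi(\xi_2,X_j,X_k),\quad \mathbf y_i=-\psi(\xi_1,\xi_2,X_j,X_k),$$
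where $(ijk)$ is cyclic. Put $y=|\mathbf y|$. The function $p=\varphi(X_1,X_2,X_3)$ is constant, and proportional to the integral of $\varphi$ over an $\mathrm{SU}(2)$–orbit.

Let $G$ be the Gram matrix of $(\mathbf a,\mathbf b)$, let $H$ be that of $(\xi_1,\xi_2)$, and put $h=\det H$. Let $M^\circ$ be the set where the five Killing fields are independent.

On $M^\circ$ the vectors $\xi_1,\xi_2,\nabla x$ span an associative plane. If $\eta_1,\eta_2$ are the metric connection forms of the torus action, the standard form of $\varphi$ gives
$$\begin{aligned}\varphi&=-\eta_1\wedge\eta_2\wedge dx+\eta_1\wedge\omega_1+\eta_2\wedge\omega_2+h^{-1}dx\wedge\omega_3,\\ \psi&=\mathrm{vol}_4-\eta_1\wedge\eta_2\wedge\omega_3+dx\wedge(\eta_2\wedge\tilde\omega_1-\eta_1\wedge\tilde\omega_2).\end{aligned}\tag{2.1}$$
Here the $\omega_i$ are self-dual forms on the orthogonal 4-plane, and $\tilde\omega_i=\sum_{j\le2}(H^{-1})_{ij}\omega_j$. The matrix $(\omega_i\wedge\omega_j)$ equals $2\,\mathrm{diag}(H,h)\,\mathrm{vol}_4$.

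**Lemma 2.1.** *Along a level curve of $x$ in $M^\circ/\mathcal G$, the derivative of the Gram matrix of $(\mathbf a,\mathbf b,\mathbf y)$ is a nonzero multiple of $\mathrm{diag}(H,h)$. In particular $y>0$ on $M^\circ$, and $(x,y)$ are local coordinates on each slice. Moreover $G_s=H/h$, and $\mathbf a\cdot\mathbf y$ and $\mathbf b\cdot\mathbf y$ are constant along level curves.*

*Proof.* The forms $\xi_i\lrcorner\varphi$ and $\xi_2\lrcorner\xi_1\lrcorner\psi$ are closed. So on a level set of $x$ modulo the torus, $\omega_1,\omega_2,\omega_3$ are closed invariant forms. They therefore equal $d(\mathbf a\cdot\sigma)$, $d(\mathbf b\cdot\sigma)$ and $d(\mathbf y\cdot\sigma)$. Now use $d(\mathbf u\cdot\sigma)\wedge d(\mathbf v\cdot\sigma)=d(\mathbf u\cdot\mathbf v)\wedge\sigma_{123}$. ∎

### 2.2. The fundamental system

Let $A,B>0$ be functions on $\mathbb H$ such that $P=(A^2)_s$ and $Q=(B^2)_s$ are positive. On $\mathcal G\times\mathbb H$ define $\varphi$ by (2.1) with $H=\mathrm{diag}(1/Q,1/P)$ and
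$$\begin{gathered}\eta_1=d\theta_1-B_x\sigma_2,\qquad \eta_2=d\theta_2+A_x\sigma_1,\\ \omega_1=A_y\,dy\wedge\sigma_1+A\sigma_{23},\qquad \omega_2=B_y\,dy\wedge\sigma_2+B\sigma_{31},\qquad \omega_3=d(y\sigma_3).\end{gathered}\tag{2.2}$$
This is a G₂–structure with $\mathrm{vol}_4=yPQ\,dy\wedge\sigma_{123}$. Its metric is
$$g=PQ\Big(dx^2+\frac{y\,dy^2}{AB}\Big)+\frac{yBP}{A}\sigma_1^2+\frac{yAQ}{B}\sigma_2^2+\frac{AB}{y}\sigma_3^2+\frac{\eta_1^2}{Q}+\frac{\eta_2^2}{P}.\tag{2.3}$$

For a positive function $F$ write
$$L_Ff=f_{xx}+2yF\,(f^2)_{ss}.$$
Differentiating (2.1) gives
$$\begin{aligned}d\varphi&=-(B_y\,L_BA+A_y\,L_AB)\,dx\wedge dy\wedge\sigma_{12},\\ d\psi&=(L_BA\ \eta_1\wedge\sigma_{31}-L_AB\ \eta_2\wedge\sigma_{23})\wedge dx\wedge dy .\end{aligned}$$
Hence $\varphi$ is torsion-free if and only if
$$L_BA=0=L_AB .\tag{2.4}$$
This system is invariant under translation in $x$, and under the scalings
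$$(x,y,A,B)\mapsto(Nx,ny,\lambda A,\mu B),\qquad n^3=\lambda\mu N^2.\tag{2.5}$$
It is also invariant under $(x,A,B)\mapsto(-x,B,A)$. We use this last symmetry without comment to transfer statements from $A$ to $B$.

**Proposition 2.2.** *In the setting of §2.1 suppose that $p=0$, that $\mathbf a\cdot\mathbf y=\mathbf b\cdot\mathbf y=0$, and that $(x,y):M^\circ\to\mathbb H$ is a principal $\mathcal G$–bundle. Then $D=\det(\mathbf a,\mathbf b,\mathbf y)/y$ is nowhere zero, and*
$$G_{xx}-\frac{D_x}{D}G_x+4yD\,G_{ss}+\tfrac12\det(G^{-1}G_x)\,G=0.\tag{2.6}$$
*If also $\mathbf a\cdot\mathbf b=0$ and $D>0$, then $\varphi$ has the form (2.2) with $A=|\mathbf a|$ and $B=|\mathbf b|$.*

*Proof.* Since $G\ge0$ and $G_s>0$, we have $D^2=\det G>0$. Choose a section on which $\mathbf y=(0,0,y)$. Then $\mathbf a,\mathbf b$ are the columns of a $2\times2$ matrix $W$ with determinant $D$.

The closed invariant form $\omega_3-d(y\sigma_3)$ vanishes on the orbits, so it is a multiple of $dx\wedge dy$. Rotating the section about $X_3$ by a suitable angle $\chi(x,y)$ makes it zero. Then $\partial_x$ spans the kernel of $\omega_3$ modulo the torus, so it is parallel to $\nabla x$. Hence $\omega_1=d(\mathbf a\cdot\sigma)-dx\wedge\mathbf a_x\cdot\sigma$, and likewise for $\omega_2$.

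Because $\xi_i\lrcorner\varphi$ is closed, we can change the $\theta_i$ by functions so that
$$\eta_1=d\theta_1-\mathbf b_x\cdot\sigma+g_1dx,\qquad\eta_2=d\theta_2+\mathbf a_x\cdot\sigma+g_2dx .$$
The equation $d(\xi_1\lrcorner\psi)=0$ reads $d\eta_2\wedge\omega_3+dx\wedge d\tilde\omega_2=0$, and there is a similar equation for $\xi_2$. Their $\sigma_{12}$–components give $\partial_yg_i=0$, so the $g_i$ can be absorbed into the $\theta_i$. Since $H^{-1}$ is the cofactor matrix of $G_s$, the remaining components give
$$W^TW_{xx}=-2yD\,G_{ss}.$$

Next, $p=\mathbf a_x\cdot\mathbf b-\mathbf a\cdot\mathbf b_x$. So $p=0$ means that $W^TW_x=\frac12G_x$. Therefore
$$G_{xx}-\tfrac12G_xG^{-1}G_x+4yD\,G_{ss}=0,\tag{2.7}$$
which is (2.6) by the Cayley–Hamilton theorem.

If $\mathbf a\cdot\mathbf b=0$, then $\mathbf a_x\cdot\mathbf b=0$, so the direction of $\mathbf a$ depends only on $y$. When $D>0$, a further rotation $\chi(y)$ makes $W=\mathrm{diag}(A,B)$. ∎

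### 2.3. Explicit solutions

**Example 2.3 (Bryant–Salamon).** Let $e_i,e_i'$ be the left-invariant coframes on the two factors of $S^3\times S^3$, with the conventions of [FHN1, §3]. There the Bryant–Salamon structure ($\epsilon>0$) and the cone ($\epsilon=0$) take the form
$$\varphi=-\tfrac\epsilon2e_{123}+d\Big(\tfrac\rho2\sum e_i\wedge e_i'\Big),\qquad \dot\rho^{\,6}=\rho^3(3\rho+4\epsilon),$$
where the dot denotes the derivative in arc length.

Let $E$ be the diagonal generator of $\mathfrak{su}(2)$ of period $4\pi$. Let $\xi_L$ be the field it generates by left multiplication on $g$, and $\xi_R$ the field it generates by right multiplication on both factors. Take $\xi_1=\xi_R-\xi_L$ and $\xi_2=\xi_R+\xi_L$. This defines an action of $\mathcal G$ with trivial principal stabiliser, and $p=0$.

Put $u=\mathrm{Ad}_{g^{-1}}E$ and $\gamma=\langle u,E\rangle=\cos2t$. Up to signs and a common rotation,
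$$\mathbf a=\tfrac\rho2(E-u),\qquad\mathbf b=\tfrac\rho2(E+u),\qquad\mathbf y=\tfrac14\dot\rho^2(E-u)\times(E+u).$$
These vectors are orthogonal. With $w=(3\rho+4\epsilon)^{1/3}$ we obtain
$$A=\rho\sin t,\qquad B=\rho\cos t,\qquad x=(\rho+\epsilon)\gamma,\qquad y=\rho w\sin t\cos t .$$

Set $n_\pm=2(\rho+\epsilon)\pm(\rho+2\epsilon)\gamma\ge\rho$ and
$$R=2(\rho+\epsilon)(2\rho+3\epsilon)-(\rho^2+6\rho\epsilon+6\epsilon^2)\gamma>0 .$$
Implicit differentiation gives
$$\frac{A_x}{A}=-\frac1{n_+},\qquad P=\frac w{n_+},\qquad A_{xx}=\frac{2(1+\gamma)AR}{n_+^3n_-},\qquad (A^2)_{ss}=-\frac{2R}{\rho w\,n_+^3n_-}.\tag{2.8}$$
The signs in (2.8), together with (2.7), show that $D>0$. So $\varphi$ has the form (2.2), and (2.8) confirms (2.4) directly. The boundary values are $A=(-\epsilon-x)_+$ and $B=(x-\epsilon)_+$.

The group $\Gamma_{k,l}$ is generated by $\exp\frac{4\pi\xi_2}{2k+1}$ and $\exp\frac{4\pi\xi_1}{2l+1}$. Thus $\mathcal G$ acts on the quotient, again with trivial principal stabiliser, after we divide $\xi_2$ by $2k+1$ and $\xi_1$ by $2l+1$. Up to overall scale, this applies (2.5) with $N=1$, $\lambda=2k+1$ and $\mu=2l+1$. We write $(A_{\mathrm C},B_{\mathrm C})$ for the resulting solution when $\epsilon=0$. It describes $\mathrm C/\Gamma_{k,l}$.

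**Example 2.4 (flat model).** For a constant $\beta>0$, let $A^\beta$ be the positive root of
$$A^2(A+x)=y^2/2\beta .$$
Then $P=1/(\beta(3A+2x))$ and $A_{xx}=6A(A+x)/(3A+2x)^3>0$, and $(A^\beta,\beta y)$ solves (2.4). The boundary value of $A^\beta$ is $(-x)_+$. With $Z=A+x$ the metric is
$$\beta\Big(\frac{dA^2}{A}+A\big((\sigma_1-d\theta_2)^2+\sigma_2^2+\sigma_3^2\big)+\frac{dZ^2}{2Z}+2Z\,d\theta_2^2\Big)+\frac{d\theta_1^2}{\beta^2}.$$
This is a flat metric on $\mathcal G\times_{\mathrm U(2)}(\mathbb C^2\oplus\mathbb C)$. The parallel form $\varphi$ extends smoothly over this space.

## 3. Global solutions on the half-plane

### 3.1. Maximum principles

For $f>0$ put
$$S(f)=\frac{(f^2)_{ss}}{2f}=f_{ss}+\frac{f_s^2}{f}.$$
This expression is homogeneous of degree one and subadditive. We call $f$ a *saddle function* if $f_{xx}\ge0$ and $S(f)\le0$. The functions in Examples 2.3 and 2.4 are saddle functions, and so are sums of saddle functions. For saddle functions,
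$$L_F(f_1+f_2)\le L_Ff_1+L_Ff_2,\qquad L_F(\lambda f)=\lambda L_{\lambda F}f,\qquad L_Ff\le L_{F'}f\ \text{ if }F\ge F'.\tag{3.1}$$
We fix the auxiliary function $q=(1+s)^{1/4}$, for which $S(q)<0$.

**Lemma 3.1.** *Let $\Omega\subset\mathbb H$ be open and bounded, and let $f,g$ be positive and $C^2$ in $\Omega$ and continuous on $\overline\Omega$. Suppose that $f$ is a saddle function, that $L_Ff\le0\le L_Fg$, and that $g\le f$ on $\partial\Omega$. Then $g\le f$ in $\Omega$.*

*Proof.* For $\delta>0$, the saddle function $f_\delta=f+\delta q$ satisfies $L_Ff_\delta<0$. At an interior maximum $\lambda>1$ of $g/f_\delta$ we would have $0\le L_Fg\le L_F(\lambda f_\delta)\le\lambda L_Ff_\delta<0$. So $g\le f_\delta$, and we let $\delta\to0$. ∎

**Lemma 3.2.** *Let $(A,B)$ and $(A',B')$ solve (2.4) on a connected open set, and suppose that one of the two pairs consists of saddle functions. If $\max(A/A',B'/B)$ attains a maximum $\lambda>1$, then it is constant.*

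*Proof.* We have $A\le\lambda A'$ and $B'\le\lambda B$, and by symmetry we may assume that $A=\lambda A'$ at some point. If $A'$ is a saddle function, then (3.1) gives $L_B(\lambda A')\le0=L_BA$. If $A$ is one, then $L_{B'}(A/\lambda)\ge0=L_{B'}A'$. In both cases the strong maximum principle gives $A\equiv\lambda A'$. ∎

### 3.2. The Dirichlet problem on rectangles

**Proposition 3.3.** *Let $\hat A,\hat B$ be smooth saddle functions on $\mathbb H$, and let $\mathcal R_n=[-n,n]\times[1/n,n]$. Then (2.4) has a solution by saddle functions in $\mathcal R_n$ with boundary values $\hat A,\hat B$.*

*Proof.* Use the coordinates $(x,s)$. Let $T$ be truncation to a compact interval of positive numbers containing the values of the data. Given $\tau\in[0,1]$ and $\bar A,\bar B\in C^1(\mathcal R_n)$, solve
$$A_{xx}+\big(1-\tau+4\tau y\,T(\bar A)T(\bar B)\big)A_{ss}=-4\tau y\,T(\bar B)\bar A_s^2,\qquad A|_{\partial\mathcal R_n}=\hat A,$$
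and the corresponding problem for $B$. There is no mixed derivative, so odd reflection of $A-\hat A$ in the sides turns this into an equation on a torus. The interior $W^{2,r}$ theory, for large $r$, then gives a compact solution map on $C^1$. This map is constant for $\tau=0$.

A fixed point obeys the maximum principle, so the truncations are inactive. Each component then satisfies a uniformly elliptic scalar equation with quadratic gradient growth. The Hölder estimate of [Tr] gives a modulus of continuity for $A$ and $B$, and hence for the coefficients. The $W^{2,r}$ estimate, with the usual interpolation on small balls, now gives a $C^1$ bound. The Leray–Schauder theorem [GT, Chapters 9 and 11] provides a solution for $\tau=1$, which is smooth in the interior.

To prove convexity, fix $\delta>0$ and maximise
$$\frac{A(x,s)}{d(s)},\qquad d(s)=\vartheta A(x_-,s)+(1-\vartheta)A(x_+,s)+\delta q(s),\qquad x=\vartheta x_-+(1-\vartheta)x_+,$$
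over $x_-\le x_+$, $\vartheta\in[0,1]$ and $s$. Suppose the maximum is $\lambda>1$. Then $x_-<x<x_+$. Also $s$ is interior, because the data on the horizontal sides are convex.

Varying $\vartheta$ shows that $A_{xx}\le0$ at $(x,s)$, so $S(A)\ge0$ there. If $x_\pm$ is interior, varying it with $x$ fixed shows that the chord supports the graph of $A$ at $x_\pm$. Then $A_{xx}\ge0$ and $S(A)\le0$ at $(x_\pm,s)$. If $x_\pm$ lies on a vertical side, the last inequality holds for the data. By subadditivity $S(d)<0$.

Thus $A^2-\lambda^2d^2$ has positive second derivative in $s$ at its maximum, which is impossible. Letting $\delta\to0$ shows that $A$ is convex in $x$. The equation then gives $S(A)\le0$. ∎

Locally bounded families of saddle functions are locally uniformly Lipschitz. With a positive lower bound, elliptic regularity therefore makes families of saddle solutions compact in $C^\infty_{\mathrm{loc}}$.

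### 3.3. Solutions with piecewise linear boundary values

Choose points $x_k<\dots<x_0<x_0'<\dots<x_l'$. With $m_0=1$ and $m_j=2$ for $j\ge1$, put
$$a(x)=\sum_{j=0}^km_j(x_j-x)_+,\qquad b(x)=\sum_{j=0}^lm_j(x-x_j')_+ .\tag{3.2}$$
We write $\alpha=A/y$ and $\beta=B/y$.

**Definition 3.4.** A solution of (2.4) on $\mathbb H$ by saddle functions is *admissible* if:

- it extends continuously to $y=0$ with boundary values $(a,b)$;
- $\alpha$ is locally bounded on $\{x>x_0,\ y\ge0\}$, and $\beta$ is locally bounded on $\{x<x_0',\ y\ge0\}$;
- $A,B\to\infty$ as $y\to\infty$ for each fixed $x$.

By concavity in $s$, an admissible solution has $P,Q>0$, and $\alpha,\beta$ have positive lower bounds on bounded sets.

Let $(A_*,B_*)$ be the solution from Example 2.3, rescaled and translated to have boundary values $(2k+1)(x_0-x)_+$ and $(2l+1)(x-x_0')_+$. By (2.8), $A_*$ decreases and $B_*$ increases in $x$.

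**Proposition 3.5.**

(i) *There is an admissible solution such that, for some $T>0$,*
$$A_*(x+T,y)\le A\le A_*(x-T,y),\qquad B_*(x-T,y)\le B\le B_*(x+T,y).\tag{3.3}$$

(ii) *For any $\mu_1,\mu_2>0$ there is an admissible solution such that*
$$0\le A-\mu_1y\le\sum m_jA^{\mu_2}(x-x_j,y),\qquad 0\le B-\mu_2y\le\sum m_jA^{\mu_1}(x_j'-x,y).\tag{3.4}$$

*Proof.* (i) Let $(A_n,B_n)$ be the solutions given by Proposition 3.3 for
$$\hat A=\sum\frac{m_j}{2k+1}A_*(x+x_0-x_j,y),\qquad \hat B=\sum\frac{m_j}{2l+1}B_*(x+x_0'-x_j',y).$$
For large $T$ and $\lambda$ these data satisfy (3.3) and
$$\lambda^{-1}A_*\le\hat A\le\lambda A_*,\qquad\lambda^{-1}B_*\le\hat B\le\lambda B_* .$$
The translates of $(A_*,B_*)$ are solutions, and so are the pairs $(\lambda^{\pm1}A_*,\lambda^{\mp1}B_*)$. By Lemma 3.2, $(A_n,B_n)$ obeys the same inequalities as the data. A subsequence therefore converges to a solution on $\mathbb H$, and only the boundary values remain to be checked.

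We have $\hat A\ge a$, so concavity in $s$ gives $A_n\ge a$. For the upper bound fix $x_*$ and $\delta>0$. On $\{|x-x_*|\le1,\ y\le1\}$ consider the saddle function
$$f=\sqrt{\big(a(x_*)+\delta+K(x-x_*)^2\big)^2+K'y}.$$
Since $B_n\ge cy$ there, $L_{B_n}f\le6K-cK'/2y$. Choose $K$, and then $K'$, large. Then $f$ is a supersolution, and it dominates $A_n$ on the boundary of the part of this box in $\mathcal R_n$, for all large $n$. Lemma 3.1 gives $A\le f$. Hence $A\to a(x_*)$ at $(x_*,0)$.

(ii) Take as $\hat A,\hat B$ the upper bounds for $A,B$ in (3.4). The function $\mu_1y$ is annihilated by every $L_F$. So Lemma 3.1 gives $A_n\ge\mu_1y$, and similarly $B_n\ge\mu_2y$. By (3.1), $L_{B_n}\hat A\le0$, and so $A_n\le\hat A$. As before $A_n\ge a$. The limit is admissible because $A^\mu\le y/\sqrt{2\mu x}$ for $x>0$. ∎

## 4. Smooth extension over the singular orbits

### 4.1. The manifolds $X_{k,l}$

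We obtain $X_{k,l}$ from $\mathcal G\times\overline{\mathbb H}$ by collapsing the cosets of a subgroup over each boundary point. The points $x_j,x_j'$ are called *corners*, and the intervals between them *edges*.

| Boundary stratum | Subgroup | Normal representation |
|---|---|---|
| edge with $a>0$ | circle generated by $X_1-a'\xi_2$ | $\mathbb C$ |
| edge with $b>0$ | circle generated by $X_2+b'\xi_1$ | $\mathbb C$ |
| edge $(x_0,x_0')$ | $\mathrm{SU}(2)$ | $\mathbb C^2$ |
| corners $x_j,x_j'$ with $j\ge1$ | $T^2$, generated by the adjacent circles | $\mathbb C^2$ |
| corners $x_0,x_0'$ | $\mathrm U(2)$, generated by the adjacent groups | $\mathbb C^3$ |

The slopes $a',b'$ are odd, so the circles have period $2\pi$. Adjacent slopes differ by 2, so adjacent circles form a basis of the lattice of $T^2$. Hence $X_{k,l}$ is a manifold, and its equivariant diffeomorphism type depends only on $k$ and $l$. The normal radius is $y$ on the first two kinds of edge and $2\sqrt y$ on the third. At the corners we use the charts of the flat models in §4.3.

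The manifold retracts onto the part lying over $[x_k,x_l']\times\{0\}$. Over $[x_0,x_0']$ lies a 3-sphere $L_0$. Over $[x_k,x_0]$ lies $S^1\times E_k$, attached to $L_0$ along a circle. Here $E_k$ is a chain consisting of $\mathbb{CP}^2$ and $k-1$ sphere bundles over $S^2$, with consecutive members meeting in a 2-sphere. The other side is the same with $l$ in place of $k$. It follows that $X_{k,l}$ is simply connected, with $b_2=k+l$ and $b_3=k+l+1$. For $j\ge1$ we let $L_j$ and $L_j'$ be the orbits over $x_j$ and $x_j'$.

The aim of this section is the following result.

**Proposition 4.1.** *The G₂–structure (2.2) of an admissible solution extends to a smooth torsion-free G₂–structure on $X_{k,l}$.*

### 4.2. The edges

Let $\Delta_d$ denote the radial Laplacian on $\mathbb R^d$.

**Lemma 4.2.** *An admissible solution has the following properties.*

(i) *Locally in $\{x<x_0',\ y\ge0\}$, $\beta$ is Lipschitz in $x$ and $|\beta-\beta(x,0)|\le Cy^{1/2}$. Locally in $\{x<x_0,\ y\ge0\}$, $\beta$ is Lipschitz and $0\le A-a\le Cy$.*

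(ii) *Suppose $a$ is positive and affine on $[x_*-2\ell,x_*+2\ell]$, where $\ell\le1$. Then $\beta$ and $U=\ell(A-a)/y^2$ are smooth functions of $((x-x_*)/\ell,\ y^2/\ell^2)$ on $[-1,1]\times[0,1]$, with bounds independent of $\ell$.*

(iii) *Over $(x_0,x_0')$, the functions $\alpha$ and $\beta$ are smooth in $(x,y)$ up to $y=0$.*

The proof is local. Its constants depend only on local upper and lower bounds for $A,\beta$, or for $\alpha,\beta$. The lemma therefore applies uniformly to the rescaled solutions used below.

*Proof.* (i) The function $\beta$ is bounded and convex in $x$. So $|\beta_x|\le C$, and $\int\chi\beta_{xx}\,dx\le C$ for a cutoff $\chi(x)$. The second equation in (2.4) reads $Q_y=-y\beta_{xx}/A$. Since $A\ge cy$,
$$\int\chi\,|Q(x,y)-Q(x,0)|\,dx\le Cy,$$
and the bound improves to $Cy^2$ where $A\ge c$. The same bounds hold for $\beta^2$, which is the mean of $Q$ over $[0,s]$.

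A Lipschitz function of one variable with $L^1$ norm $\delta$ is $O(\delta^{1/2})$. Hence $\beta-\beta(x,0)$ is $O(y^{1/2})$, respectively $O(y)$. By concavity, $Q$ lies between $Q(x,0)$ and the difference quotient of $B^2$ over $[s,2s]$. So the same pointwise bounds hold for $y\beta\beta_y=Q-\beta^2$.

The first equation in (2.4) can be written as
$$\mathcal L(A^2)=2A_x^2,\qquad \mathcal L=\partial_x^2+\beta A\,(\partial_y^2-y^{-1}\partial_y).\tag{4.1}$$
Let $x_*<x_0$ and $r=|(x-x_*,y)|$. Then $\mathcal Lr\le1/r$ and $\mathcal Ly\le-c/r$. For large $K,K'$, the maximum principle gives $A^2\le a(x_*)^2+K(r+K'y)$ near $(x_*,0)$. Setting $x=x_*$ gives $A-a\le Cy$.

(ii) Rescale $(x-x_*,y)$ by $1/\ell$ and put $\tilde P=\ell P$. Then
$$A=a+\ell y^2U,\qquad \tilde P=A(2U+yU_y),\qquad \tilde P_y=-yU_{xx}/\beta .$$
The mean of $\tilde P$ over $[0,s]$ is $(A+a)U$, and it bounds $\tilde P$ from above.

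By (i), $y^2U\le Cy$. So $\int\chi\,yU_{xx}\,dx=\int\chi''yU\,dx\le C$. Integrating in $y$ bounds $\int\chi\tilde P\,dx$, and hence $\int\chi U\,dx$. Since $U$ is nonnegative and convex in $x$, it is locally bounded and Lipschitz in $x$.

The argument of (i), applied now to $\tilde P$, gives $U_y=O(1)$. Thus $U$ and $\beta$ are Lipschitz functions on a domain in $\mathbb R\times\mathbb R^4$. Away from the axis they satisfy
$$U_{xx}+\beta A\,\Delta_4U+\ell\beta(2U+yU_y)^2=0,\qquad \beta_{xx}+\beta A\,\Delta_4\beta+A\beta_y^2=0.\tag{4.2}$$
The axis has codimension 4, so these equations hold weakly across it. Elliptic regularity gives the claim.

(iii) By (i), $\alpha$ and $\beta$ are Lipschitz on $\mathbb R\times\mathbb R^6$ with radial variable $2\sqrt y$. They satisfy
$$\alpha_{xx}+\tfrac12\beta\,\Delta_6(\alpha^2)=0,\qquad\beta_{xx}+\tfrac12\alpha\,\Delta_6(\beta^2)=0,$$
and we conclude in the same way. ∎

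On an edge with $a>0$, the forms
$$d\theta_1,\quad d\theta_2+a'\sigma_1,\quad\sigma_{23},\quad y\,dy,\quad y^2\sigma_1,\quad y\sigma_2,\quad y\sigma_3$$
are smooth. By (2.2), $\varphi$ is a polynomial in these forms, $dx$, and their differentials. Its coefficients are smooth expressions in $U$, $\beta$ and their derivatives with respect to $(x,s)$. On the middle edge the same holds with the forms $d\theta_i$, $dy$, $y\sigma_i$ and the functions $\alpha,\beta$. By (2.3) the metric remains nondegenerate. So $\varphi$ extends smoothly over all the edges.

### 4.3. The corners

Translate the corner under consideration to $x=0$, and put $\beta_*=\beta(0,0)$.

**Lemma 4.3.**

(i) *At $x_j$ with $j\ge1$, write $a=a_*+a_1x+|x|$ near 0, and put $\kappa=a_*\beta_*$ and $r=\sqrt{x^2+y^2/\kappa}$. Then $A=a_*+a_1x+r+O(r^{3/2})$.*

(ii) *At $x_0$ we have $A=A^{\beta_*}+O(\varepsilon^{5/2})$ on the box $\mathcal B_\varepsilon=\{|x|\le\varepsilon^2,\ y\le\varepsilon^3\}$.*

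*Proof.* (i) Lemma 4.2 gives $\beta A=\kappa+O(r)$. Hence
$$\mathcal Lr=\frac{y^2}{\kappa r^3}\Big(1-\frac{\beta A}{\kappa}\Big)=O(1).$$
Let $v=A^2-a_*^2-2a_*(a_1x+r)$. By (4.1), $\mathcal Lv$ is bounded, and $v=O(x^2)$ on the axis. We have $\mathcal Ly^{3/2}=-\frac34\beta Ay^{-1/2}$ and $\mathcal Lr^{3/2}=O(r^{-1/2})$. So a multiple of $r^{3/2}+Ky^{3/2}$, with $K$ large, is a barrier for $\pm v$.

(ii) Write $A^\flat=A^{\beta_*}$. On the outer boundary of a fixed small box, $A$ and $A^\flat$ are comparable, and on the axis they agree. For large $\lambda$ we have $L_B(\lambda A^\flat)\le0$ and $L_{\beta_*y}(\lambda A)\le0$. By Lemma 3.1, $A$ and $A^\flat$ are comparable throughout the box.

On $\mathcal B_R$ we have $\beta=\beta_*+O(R)$, so the two differential inequalities hold there with $\lambda=1+CR$. Put $f=KA^\flat(x+R^2/2,y)$. By homogeneity we can choose $K$ independent of $R$ so that $f$ dominates $A$ and $A^\flat$ on the outer boundary of $\mathcal B_R$, and is a supersolution of both equations. By (3.1) and Lemma 3.1,
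$$A\le\lambda A^\flat+f,\qquad A^\flat\le\lambda A+f\qquad\text{on }\mathcal B_R .$$
For $\varepsilon\ll R$ we have $f=O(\varepsilon^3/R)$ and $A^\flat=O(\varepsilon^2)$ on $\mathcal B_\varepsilon$. Take $R=\varepsilon^{1/2}$. ∎

**Lemma 4.4.** *A G₂–structure of class $C^{0,\delta}$ that is smooth and torsion-free away from a submanifold of codimension at least 2 is smooth in harmonic coordinates.*

*Proof.* The equations $d\varphi=0=d\psi$ hold weakly, since the forms are bounded. Schauder theory gives harmonic coordinates of class $C^{1,\delta}$. In these coordinates $\varphi$ is a $C^{0,\delta}$ weak solution of a system $\partial_iF^i(\varphi)=0$, made up of the two equations above and $\partial_i(\sqrt{\det g}\,g^{ij})=0$.

The linearisation of this system at a constant G₂–form has injective symbol. Indeed, the metric part of a plane wave solution solves the linearised Ricci-flat equation in harmonic gauge, so it vanishes. The linearisation of $\nabla\varphi=0$ then forces the whole wave to vanish. Difference quotients and Schauder estimates give smoothness. ∎

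*Proof of Proposition 4.1.* At each corner we compare $\varphi$ with a smooth model $\varphi^\flat$.

At $x_0$ the model is Example 2.4. Rescale $\mathcal B_\varepsilon\setminus\mathcal B_{\varepsilon/2}$ to unit size by (2.5), leaving $\beta$ unchanged. Lemma 4.2 bounds the rescaled solutions in every $C^j$, in the variables appropriate to each edge. Lemmas 4.2 and 4.3 show that they converge uniformly to the model at a rate given by a positive power of $\varepsilon$. By interpolation the same is true in each $C^j$.

At $x_j$ with $j\ge1$, define $\varphi^\flat$ by (2.2) with three substitutions: $\beta$ becomes $\beta_*$, undifferentiated factors $A$ become $a_*$, and derivatives of $A$ become those of $a_1x+r$. With $\tilde y=y/\sqrt\kappa$, the metric normal to the corner orbit is
$$\beta_*\Big(r^{-1}(dx^2+d\tilde y^2+\tilde y^2\sigma_1^2)+r\big(d\theta_2+(a_1+x/r)\sigma_1\big)^2\Big).$$
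This is flat $\mathbb C^2$ in Gibbons–Hawking form. The form $\varphi^\flat$ is built from a constant multiple of $d\theta_1\wedge\sigma_{23}$ and the products of $d\theta_1,\sigma_2,\sigma_3$ with the parallel self-dual forms of this metric. It is therefore smooth on $\mathcal G\times_{T^2}\mathbb C^2$.

Where $r\sim\varepsilon$, divide $x$, $y$, $A-a_*$ and $B$ by $\varepsilon$, and divide $d\theta_1,\sigma_2,\sigma_3$ by $\varepsilon^{1/2}$. Then $\varepsilon^{-3/2}\varphi$ is given by the same formula in the new variables, except that undifferentiated factors $A=a_*+O(\varepsilon)$ are not rescaled. Lemma 4.2(ii) with $\ell\sim\varepsilon$, Lemma 4.3 and interpolation again give convergence to the model at a power rate.

In both cases, if $\varrho$ is the distance to the corner orbit, then for some $\delta>0$
$$|\varphi-\varphi^\flat|+\varrho\,|\nabla(\varphi-\varphi^\flat)|=O(\varrho^\delta).$$
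So $\varphi$ extends as a $C^{0,\delta}$ G₂–structure, and Lemma 4.4 applies. The harmonic atlas is $C^1$–compatible with the original one, so the diffeomorphism type is unchanged. ∎

## 5. Existence of complete metrics

**Periods.** By (2.2),
$$V_0=4\pi^2(x_0'-x_0),\qquad V_j=8\pi^2a(x_j),\qquad V_j'=8\pi^2b(x_j').$$
Since $a(x_j)-a(x_{j-1})=(2j-1)(x_{j-1}-x_j)$, these formulas identify the data (3.2), modulo translation, with $\Pi_{k,l}$. In particular the $k+l+1$ cycles are independent in homology. They are associative, being components of the fixed sets of $\mathrm{SU}(2)$ or of circles.

**Holonomy.** Suppose that one of our metrics is complete and has holonomy smaller than G₂. As $X_{k,l}$ is simply connected, it splits as $\mathbb R^d\times Y$ with maximal $d\in\{1,3,7\}$. The compact associative $L_0$ is minimal, so it lies in a copy of $Y$. This excludes $d=3$ and $d=7$, where $\varphi|_Y=0$. If $d=1$, then $\mathrm{SU}(2)$ acts trivially on the line, and its fixed set $L_0$ would be noncompact. So completeness implies holonomy G₂.

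*Proof of Theorem A.* Use the solution in Proposition 3.5(i). Put $N=|x|+y^{3/4}$, which is comparable to $r^3$ on the cone. Example 2.3 gives $|\partial_x\log A_*|\le C/N$ and $A_*/A_{\mathrm C}=1+O(N^{-1})$ for large $N$. By (3.3),
$$A/A_{\mathrm C}=1+O(N^{-1}),\qquad B/B_{\mathrm C}=1+O(N^{-1}).$$

Rescale the region of size $N$ to unit size by (2.5) with $\lambda=\mu=N$. Away from the axis, interior estimates bound all derivatives of the difference from the cone by $C/N$.

Near the left edge, $a$ differs from its conical value by a constant of size $O(N^{-1})$. Lemma 4.2 bounds $(U,\beta)$ in every $C^j$. By (4.2), the difference between $(U,\beta)$ and its conical value solves a linear elliptic system with bounded smooth coefficients and right-hand side $O(N^{-1})$. Its $L^1$ norm for the measure $y^3\,dx\,dy$ on $\mathbb R\times\mathbb R^4$ is $O(N^{-1})$. Hence it is $O(N^{-1})$ in every $C^j$. The right edge is the same.

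The outer edges have the same stabilisers as on the cone. So the coordinates $(x,y)$ identify the two ends, and $|\nabla^j(\varphi-\varphi_{\mathrm C})|=O(r^{-3-j})$. ∎

*Proof of Theorem D.* Use the solution in Proposition 3.5(ii). Since $A^\mu\le(-x)_++Cy^{2/3}$, we have $\alpha\to\mu_1$ and $\beta\to\mu_2$ as $y/(1+|x|)\to\infty$. By concavity, $P\to\mu_1^2$ and $Q\to\mu_2^2$ in this limit, and $P\ge\mu_1^2$, $Q\ge\mu_2^2$ everywhere. This gives the stated suprema of $|\xi_2|=P^{-1/2}$ and $|\xi_1|=Q^{-1/2}$.

Translate so that $x_0<0<x_0'$. On $\{x\le0\}$, (3.4) gives $Q\le\beta^2\le C$ and $A\le C(1+|x|+y)$. The corresponding bounds hold on $\{x\ge0\}$. By (2.3),
$$|dx|^2\le C,\qquad|dy|^2\le C(1+|x|+y).$$
So the proper function $\sqrt{1+x^2+y}$ has bounded gradient, and the metric is complete.

The volume measure on $\mathbb H$ is a constant multiple of $PQ\,dx\,ds$. A ball of radius $R$ lies in $\{|x|\le CR,\ y\le CR^2\}$. For $x\le0$ in this region, $\int PQ\,ds\le CA^2\le CR^4$, and similarly for $x\ge0$. The ball therefore has volume at most $CR^5$.

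Conversely, the set $\{|x|\le R,\ R^2\le y\le2R^2\}$ has volume at least $cR^5$. On this set, and on the ray $\{x=0,\ y\ge1\}$, the quotient metric is comparable to $dx^2+dy^2/y$. The set thus lies in a ball of radius $CR$. ∎

## 6. Classification of AC metrics

Throughout this section $(M,\varphi)$ is asymptotic to $\mathrm C/\Gamma_{k,l}$. We use the following results of Karigiannis–Lotay. Part (i) is [KL, Propositions 6.3 and 6.8], applied to quotients as in [FHN1, Remark 7.4]. Part (ii) is [KL, Corollary 6.10].

**Theorem 6.1** (Karigiannis–Lotay). *Let $M$ be an AC G₂–manifold of negative rate asymptotic to $\mathrm C/\Gamma$, where $\Gamma$ is a finite group of automorphisms acting freely on $S^3\times S^3$.*

(i) *Every infinitesimal automorphism of the nearly Kähler link is asymptotic to a vector field on $M$ preserving $\varphi$.*

(ii) *If $\Gamma$ is trivial, then $M$ is a Bryant–Salamon manifold $S^3\times\mathbb R^4$.*

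An element of the compact group of automorphisms of $M$ that acts trivially on the link at infinity is the identity. Indeed, it generates a compact group of diffeomorphisms that are all $C^1$–close to the identity far out. So (i) gives an action of $\mathcal G$. By [GK] we may take the identification of the ends to be equivariant.

The group $\pi_1(M)$ is finite, because $M$ is Ricci-flat with Euclidean volume growth [Li]. Thus §2.1 applies. By the asymptotics, $(x,y)$ is proper and the principal stabiliser is trivial.

### 6.1. The singular orbits

By Lemma 2.1, the stabiliser of a point of $M^\circ$ acts trivially on its slice, and so is trivial. At any other point the stabiliser algebra is a nonzero subalgebra of $\mathfrak g_2$.

A nonzero element of $\mathfrak g_2$ annihilates a line or an associative 3-plane, and a maximal torus fixes only a line. Elements of $\mathbb R^2=\langle\xi_1,\xi_2\rangle$ in the stabiliser act trivially on the orbit. This leaves four possibilities, in which $X\in\mathfrak{su}(2)$ is a unit vector and $v,\xi\in\mathbb R^2$:

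- **(E)** $\langle X+v\rangle$, with slice $\mathbb R\oplus\mathbb C$;
- **(F)** $\mathfrak{su}(2)$, with slice $\mathbb R\oplus\mathbb C^2$;
- **(R)** $\langle X+v,\xi\rangle$, with slice $\mathbb C^2$;
- **(C)** $\mathfrak{su}(2)\oplus\langle\xi\rangle$, with slice $\mathbb C^2\oplus\mathbb C$.

Types E and F are edges of $M/\mathcal G$, along which $dx\ne0$. A corner of type R joins two edges of type E. A corner of type C joins an edge of type E to one of type F.

To second order at a corner, $x$ is a moment map for $\xi$ on the slice. The weights of $\xi$ are proportional to $(1,-1)$ or $(1,1,-2)$, so $x$ is monotone along the boundary through the corner.

The surface $M/\mathcal G$ has finite fundamental group and one end, which is a strip. It is therefore a half-plane, and $x$ parametrises its boundary.

At points of type E and R, equivariance gives $\mathbf a=\mathbf c_1X$ and $\mathbf b=\mathbf c_2X$, and $\mathbf y$ is parallel to $X$. This defines a continuous vector $\mathbf c(x)\in\mathbb R^2$, up to an overall sign on each interval of such points. At points of type F and C we put $\mathbf c=0$.

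**Lemma 6.2.**

(i) *On an edge of type E, $v\in\mathbb Z^2$ and $v_1+v_2$ is odd. Moreover $\mathbf c'=(-v_2,v_1)$ and $\mathbf c\cdot v=-p$.*

(ii) *At a corner of type R, $\mathbf c\ne0$, and the jump of $\mathbf c'$ is a positive multiple of $\mathbf c$. If the jump is parallel to a coordinate axis, it has length 2.*

(iii) *At a corner of type C with $\xi=\xi_2$, the adjacent edge of type E has $v=(0,\pm1)$.*

*Proof.* (i) The generator $X+v$ has weight 1 on the tangent space of the orbit. As it lies in $\mathfrak g_2$, it has weight $\pm1$ on the slice. The slice representation is faithful, so $\exp2\pi(X+v)=1$ in $\mathcal G$. This is the integrality statement.

Take $X=X_1$. Then $\mathbf c_i=\varphi(\xi_i,X_2,X_3)$, and the differential of this function is $\varphi(\xi_i,X_1,\cdot)$ up to a universal sign. Substituting $X_1=-v$ gives $\mathbf c'$, with the sign read off from (2.3). The same substitution in $p=\varphi(X_1,X_2,X_3)$ gives $p=-\mathbf c\cdot v$.

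(ii) The orbit is fixed by $\xi$, so it is associative, and hence $\mathbf c\neq0$. Let $v_\pm$ label the adjacent edges. By (i), $v_+-v_-$ is orthogonal to $\mathbf c$, so the jump is parallel to $\mathbf c$.

The elements $X+v_\pm$ have weights $(\pm1,0)$ and $(0,\pm1)$ on the slice. So $v_+-v_-$ is primitive in the lattice of integer vectors with even sum. This gives the statement about length.

It remains to find the sign. Choose $w\in\mathbb R^2$ with $\mathbf c\cdot w>0$, and let $f=G(w,w)^{1/2}$. For suitably scaled slice coordinates $z_\pm$, up to fourth-order terms,
$$x=x_*+|z_+|^2-|z_-|^2,\qquad f=f_*+(\mathbf c'_+\cdot w)|z_+|^2-(\mathbf c'_-\cdot w)|z_-|^2 .$$
Along the level curve $x=x_*$ the derivative of $G$ is definite, by Lemma 2.1. Since $G\ge0$ and $G$ is singular at the corner, $G$ increases away from the corner. Hence $(\mathbf c_+'-\mathbf c_-')\cdot w\ge0$. The jump is nonzero, so it is a positive multiple of $\mathbf c$.

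(iii) Let $(u,u,-2u)$ be the weights of $\xi_2$. Since $\exp2\pi\xi_2=-1\in\mathrm{SU}(2)$, the number $2u$ is an odd integer. The adjacent edge has $v=(0,v_2)$ with $|2uv_2|=1$. As $v_2$ is an integer, $v_2=\pm1$. ∎

The two unbounded edges have the same stabilisers as on the cone. Thus $\mathbf c'=\pm(2k+1,0)$ for $x\ll0$, and $\mathbf c'=\pm(0,2l+1)$ for $x\gg0$.

### 6.2. Reduction to the fundamental system

**Proposition 6.3.** *If $p=0$, then $(x,y)$ identifies $M/\mathcal G$ with $\overline{\mathbb H}$. Moreover $\varphi$ has the form (2.2) for a solution of (2.4) whose boundary values have the form (3.2).*

*Proof. The boundary values.* By Lemma 6.2, on any interval where $\mathbf c\ne0$, its direction is constant and $|\mathbf c|$ is convex. Once $|\mathbf c|$ starts to increase, it therefore keeps its direction for all larger $x$.

The directions at $-\infty$ and $+\infty$ differ, so $\mathbf c$ has a first zero $x_0$. This cannot lie inside an edge of type E, since $|\mathbf c|$ would increase after it with the same direction. So $x_0$ is a corner of type C. It is followed by an edge of type F, which ends at a corner $x_0'$ of type C. After $x_0'$, $|\mathbf c|$ increases.

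By Lemma 6.2, the slopes of $|\mathbf c|$ run from $-(2k+1)$ to $-1$ on the left and from $1$ to $2l+1$ on the right, in steps of 2. Thus $G(x,0)=\mathrm{diag}(a^2,b^2)$ on the boundary, with $a,b$ as in (3.2).

*The coordinates.* On the leftmost edge $\mathbf b=0$. By Lemma 2.1, $\mathbf b\cdot\mathbf y$ vanishes on an open set, and so everywhere by real analyticity. Similarly $\mathbf a\cdot\mathbf y=0$.

Hence $y=0$ at points of type E and R, where $\mathbf y$ is parallel to $X$ and $\mathbf c\ne0$. It also vanishes at points of type F and C. So $(x,y):M^\circ/\mathcal G\to\mathbb H$ is a proper local diffeomorphism, and thus a diffeomorphism. Proposition 2.2 applies. We have $D>0$, because this holds on the cone.

At infinity, $G_s=H/h$ is asymptotic to its value on the cone. Integrating in $s$ from the boundary gives
$$G=(1+o(1))\,\mathrm{diag}(A_{\mathrm C}^2,B_{\mathrm C}^2)\qquad\text{as }(x,y)\to\infty,\tag{6.1}$$
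as quadratic forms, uniformly up to the axis.

*Diagonalisation.* Put $T=\operatorname{tr}G$ and $\tau=G_{12}/T$. All entries of $G$ satisfy the same linear equation (2.6). Hence
$$\tau_{xx}+\Big(\frac{2T_x}T-\frac{D_x}D\Big)\tau_x+4yD\Big(\tau_{ss}+\frac{2T_s}T\tau_s\Big)=0 .$$
The bounded function $\tau$ tends to zero at infinity, and at boundary points outside $[x_0,x_0']$. It also tends to zero at $x_0$, because $\xi_2$ vanishes there and $|\partial_sG_{12}|\le(|\xi_2|/|\xi_1|)\,\partial_sG_{11}$. The same holds at $x_0'$. Near $(x_0,x_0')\times\{0\}$, the function $T_s$ is continuous and positive and $T(x,0)=0$, so $sT_s/T\to1$.

Suppose that $\sup\tau>0$. By the strong maximum principle the supremum is not attained. For small $\varepsilon>0$, the maximum of $\tau+\varepsilon\log s$ over a fixed large half-disc is attained at an interior point. As $\varepsilon\to0$ these points accumulate only on $(x_0,x_0')\times\{0\}$. At such a point the equation gives
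$$0\le4yD\,\varepsilon s^{-2}(1-2sT_s/T)<0,$$
which is absurd. The same argument applies to $-\tau$. So $\mathbf a\cdot\mathbf b=0$, and Proposition 2.2 completes the proof. ∎

### 6.3. Uniqueness

*Proof of Theorem B.* Let $(A',B')$ be the solution describing $M$. Let $(A,B)$ be the solution from Theorem A with the same boundary values. We do not assume that $A',B'$ are saddle functions.

For both solutions, $P=|\xi_2|^{-2}$ and $Q=|\xi_1|^{-2}$ are continuous on $\overline{\mathbb H}$ with values in $(0,\infty]$. The function $P$ is infinite exactly at the corners $x_j$, and $Q$ exactly at the corners $x_j'$.

Fix $t>0$ and put $A^t=A(x-t,y)$ and $B^t=B(x-t,y)$. Define
$$Z_1=A'/A^t,\qquad Z_2=B^t/B',\qquad Z=\max(Z_1,Z_2).$$
We claim that $Z\le1$. By (6.1), $Z\to1$ at infinity. Near a boundary point $(x_*,0)$, the function $Z_1$ behaves as follows.

- If $x_*<x_0+t$, then $Z_1\to a(x_*)/a(x_*-t)<1$.
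- If $x_*=x_0+t$, then $A'=O(y)$ and $A^t/y\to\infty$, so $Z_1\to0$.
- If $x_*>x_0+t$, then $Z_1$ is bounded and $sP^t/(A^t)^2\to1$.

Likewise, $Z_2$ has a limit less than 1 if $x_*\ge x_0'$. If $x_*<x_0'$, then $Z_2$ is bounded and $sQ^t/(B^t)^2\to1$.

Suppose that $\Lambda=\sup Z>1$. By Lemma 3.2 it is not attained. For small $\varepsilon>0$, the maximum of $s^\varepsilon Z$ over a fixed large half-disc is attained at an interior point $z_\varepsilon$. As $\varepsilon\to0$, the values $\lambda=Z(z_\varepsilon)$ tend to $\Lambda$, and the points $z_\varepsilon$ approach the axis. Let $s_\varepsilon$ be the value of $s$ at $z_\varepsilon$.

Assume first that $Z_1(z_\varepsilon)=\lambda$ along a sequence $\varepsilon\to0$. Then any limit point falls under the third case above. The function $f=\lambda(s/s_\varepsilon)^{-\varepsilon}A^t$ touches $A'$ from above at $z_\varepsilon$. At this point
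$$\lambda^{-2}(f^2)_{ss}=((A^t)^2)_{ss}+\frac{2\varepsilon(A^t)^2}{s^2}\Big(1+2\varepsilon-\frac{2sP^t}{(A^t)^2}\Big)<((A^t)^2)_{ss}\le0 .$$
Since $\lambda B'\ge B^t$ at $z_\varepsilon$, we obtain
$$0=L_{B'}A'\le L_{B'}f<\lambda L_{B^t}A^t=0,$$
a contradiction.

Assume instead that $Z_2(z_\varepsilon)=\lambda$. Then $f=\lambda^{-1}(s/s_\varepsilon)^{\varepsilon}B^t$ touches $B'$ from below, and
$$\lambda^2(f^2)_{ss}=((B^t)^2)_{ss}+\frac{2\varepsilon(B^t)^2}{s^2}\Big(\frac{2sQ^t}{(B^t)^2}-1+2\varepsilon\Big)>((B^t)^2)_{ss}.$$
Since $A'\le\lambda A^t$ at $z_\varepsilon$ and $((B^t)^2)_{ss}\le0$, we get
$$0=L_{A'}B'\ge L_{A'}f>\lambda^{-1}L_{A^t}B^t=0,$$
again a contradiction. This proves the claim.

Letting $t\to0$ gives $A'\le A$ and $B'\ge B$. The reflection symmetry gives the opposite inequalities. So $M^\circ$ is equivariantly isomorphic to the principal part of $(X_{k,l},\varphi_V)$. The isomorphism extends to the metric completions and is smooth there.

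Finally, an equivariant isomorphism preserves $a$ and $b$ up to translation, so $V$ is unique. ∎

### 6.4. Nonzero flux

*Proof of Theorem C.* If $p=0$, apply Theorem B.

If $p\ne0$, only types E and R occur, and $\mathbf c$ is defined on the whole boundary. On the leftmost edge $\mathbf c_2$ is a nonzero constant, because $\mathbf c\cdot v=-p$. By Lemma 6.2, the slope of $|\mathbf c_2|$ then increases by a positive integer at every corner. Its final value is $2l+1=1$, so there is exactly one corner.

Thus $M$ is a $\mathbb C^2$–bundle over the corner orbit, and its sphere bundle is the link. The link and $M$ therefore have the same fundamental group. So the universal cover of $M$ is asymptotic to $\mathrm C$, and Theorem 6.1(ii) identifies it with a Bryant–Salamon manifold. ∎
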